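\documentclass{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\EE{\mathbb{E}}
\def\cal{\mathcal}
\newcommand\e{\mathrm{e}}
\newcommand\ee{\mathbf{e}}
\newcommand\im{\mathrm{i}}
\newcommand\dd{\mathrm{d}}
\newcommand\Oh{\mathrm{O}}
\newcommand\oh{\mathrm{o}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Lindel\"of Integrals and Gap Series]
{Lindel\"of Integrals and the Differential Transcendence of Gap Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jacobi's series $\sum x^{k^2}$ satisfies an algebraic differential equation.
We prove that $\sum x^{k^3}$ does not, which answers a question going back to
Lipshitz and Rubel. Neither does $\sum a_kx^{\lfloor h(k)\rfloor}$, whenever $h$
is a logarithmico-exponential function with $h(k)/k^2\to\infty$ and the $a_k$
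are bounded with non-zero mean. The reason is that the saddle points of a
Lindel\"of integral produce more independent oscillations than a differential
equation allows. We also find all polynomials~$P$ for which $\sum x^{P(k)}$
satisfies such an equation, and show that the exponents of any series that
satisfies one grow at most polynomially.
\end{abstract}

\maketitle

\section*{\bf Introduction}

It is an old problem to decide how sparse a power series can be if it solves a
differential equation. A series $f(x)$ is \emph{differentially algebraic}, or
\emph{D-algebraic}, if
\[
Q\bigl(x,f(x),f'(x),\dots,f^{(r)}(x)\bigr)=0
\]
for some non-zero complex polynomial~$Q$, and \emph{hypertranscendental}
otherwise. D-algebraicity means that $f$ and its derivatives generate a field of
finite transcendence degree over~$\C$. It is preserved by field operations and
by composition. We are concerned with \emph{gap series}
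\begin{equation}\label{gap}
f(x)=\sum_{k\ge1}a_kx^{n_k},\qquad 1\le n_1<n_2<\cdots.
\end{equation}
If the equation is linear, the recurrence on the coefficients keeps the gaps
bounded. Non-linear equations allow more, since Jacobi~\cite{Ja} found one for
the theta series $\sum x^{k^2}$. In the other direction, the series
\[
\sum x^{k!},\qquad \sum x^{2^k}
\]
are hypertranscendental. The first falls under the theorem of Maillet and
Ostrowski~\cite{Mai,Os}, by which $n_{k+1}/n_k$ must stay bounded; for the
second, see Mahler~\cite{Mah}. The gap theorem of Lipshitz and Rubel~\cite{LR}
covers all Hadamard gaps, as well as some exponents of slower, but still
superpolynomial, growth. The case of the cubes was left open, and it is recorded
as unsolved by Stanley~\cite[Ex.~6.63]{St} and Pak~\cite{Pak}. Behind it lies the
question whether the gaps can be essentially larger than Jacobi's, in the sense
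that $n_k/k^2\to\infty$.

Our starting point is the method of Flajolet, Gerhold, and Salvy~\cite{FGS}. Given
a sequence with an explicit law, they write its generating function as a
Lindel\"of integral, extract asymptotic ``elements'' from poles and saddle
points, and check these against what a linear equation permits. Non-linear
equations have no comparable list of permitted elements. They do, however, limit
the \emph{number} of elements.
\begin{quote}\small
{\bf Oscillation criterion.} If $f$ is D-algebraic and $x$ moves in the disc of
convergence, then the derivatives of~$f$ of order at most~$K$ can be correlated
with no more than $\Oh(\log K)$ independent oscillations. A function whose
derivatives carry more than this is hypertranscendental.
\end{quote}
The precise statement is Proposition~\ref{crit}. It is a quantitative relative of
Ostrowski's theorem~\cite{Os} that the exponents of a D-algebraic Dirichlet series
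have a finite basis.

For a gap series, the explicit law $h$ governs the exponents, and the Lindel\"of
representation becomes
\begin{equation}\label{lind}
\sum_{k\ge1}\e^{-t\,h(k)}=\int_{\cal C}\e^{-t\,h(s)}\frac{\dd s}{\e^{2\im\pi s}-1}.
\end{equation}
Each harmonic $\e^{2\im\pi ms}$ of the kernel has its own saddle point, hence its
own oscillating element. The frequencies of these elements are proportional
to~$m^2$ for the squares, but to $m^{3/2}$ for the cubes, and the latter have far
fewer linear relations.

In the following statement, a \emph{law} may be taken to be any real function
built from constants and the variable by field operations, $\exp$, and $\log$.
A wider class is allowed in~\S\ref{laws}.

\begin{theorem}\label{main}
$(i)$~Let $h$ be a law with $h(k)/k^2\to\infty$, and suppose that
$n_k=h(k+\oh(1))$, as is the case for $n_k=\lfloor h(k)\rfloor$. Let $(a_k)$ be a
bounded complex sequence such that either $(a_1+\dots+a_N)/N$ has a non-zero
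limit or $\inf\Re(a_k)>0$. Then the series~\eqref{gap} is hypertranscendental. In
particular, so are
\[
\sum x^{k^d}\ \ (d\ge3),\qquad
\sum x^{\lfloor k^{c}\rfloor}\ \ (c>2),\qquad
\sum_{k\ge3} x^{\lfloor k^2\log\log k\rfloor},\qquad
\sum_{k\ \mathrm{squarefree}}x^{k^3}.
\]

$(ii)$~Let $P$ be a non-constant polynomial mapping $\Z_{\ge0}$ into itself. Then
$\sum_{k\ge0}x^{P(k)}$ is D-algebraic if and only if either $\deg P=1$, or
$\deg P=2$ and $P(j-k)=P(k)$ identically for some $j\in\Z$.

$(iii)$~If the formal series~\eqref{gap}, with arbitrary non-zero complex
coefficients, is D-algebraic, then $n_k=\Oh(k^C)$ for some constant~$C$.
\end{theorem}

Jacobi's example shows that the threshold $k^2$ in Part~$(i)$ is sharp. None of
the gap theorems quoted above applies to exponents of polynomial growth, and we
know of no other that does. By Part~$(ii)$, the only polygonal numbers whose
indicator series is D-algebraic are the triangular numbers and the squares.
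Part~$(iii)$ covers all superpolynomial growth, with no regularity assumption.
For solutions that have Nesterenko's $D$-property, a bound of this type can also
be read off from his multiplicity estimates~\cite[Ch.~10]{NP}.

\smallskip\noindent
{\bf Plan of the paper.} Section~\ref{sec-lind} describes the elements
of~\eqref{lind}, and Section~\ref{sec-crit} proves the criterion. Three ranges of
gaps are then examined; see Figure~\ref{table}.
\begin{itemize}
\item[---] \emph{Superpolynomial gaps.} A count of dimensions is enough
(Section~\ref{sec-super}).
\item[---] \emph{Polynomial gaps.} The saddle points supply too many independent
elements (Section~\ref{sec-poly}). This is the range of the cubes.
\item[---] \emph{Quadratic gaps.} Here the frequencies are commensurable, and the
answer depends on the poles of a Lindel\"of integral (Section~\ref{sec-quad}).
\end{itemize}

\begin{figure}[t]\small
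\begin{center}\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ccc}
\hline\hline
\emph{Law} $h(s)$ & \emph{Phase of the $m$th element at $x=\e^{-2\im\pi/u}$}
 & \emph{D-algebraic?}\\
\hline
$s^2$ & $\frac14m^2u$ & yes\\
$(s+a)^2$ & $\frac14m^2u-am$ & exactly when $2a\in\Z$\\
$s^2\log s$ & $\sim\frac14m^2u/\log(mu)$ & no\\
$s^3$ & $2(m/3)^{3/2}u^{1/2}$ & no\\
\hline\hline
\end{tabular}
\end{center}
\caption{\small Some laws and the phases $\phi_m(1/u)$ of their
elements.}\label{table}
\end{figure}

\section{\bf Lindel\"of Representations of Gap Series}\label{sec-lind}

Throughout, we write $\ee(u):=\e^{2\im\pi u}$ and $\vartheta:=x\,\dd/\dd x$.

\subsection{Laws}\label{laws}
Fix an o-minimal expansion of the real field~\cite{vdD}. A \emph{law} is the germ
at $+\infty$ of a function definable in it. By Wilkie's theorem~\cite{Wi}, the
functions described before Theorem~\ref{main} qualify. We use only two standard
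facts. Laws are closed under field operations, differentiation, composition, and
functional inversion, where these make sense. Also, for each~$j$, a law is
ultimately monotone and of class~$C^j$.

\begin{lemma}\label{index}
A non-zero law $g$ has an \emph{index}
\[
c=\lim_{s\to\infty}\frac{sg'(s)}{g(s)}=\lim_{s\to\infty}\frac{\log|g(s)|}{\log s}
\in[-\infty,+\infty].
\]
If $c$ is finite, then $g(Ns)/g(N)\to s^c$ as $N\to\infty$, together with the
derivatives of any fixed order, uniformly on compact subsets of\/ ${]0,\infty[}$.
\end{lemma}
\begin{proof}
The first limit exists because $sg'/g$ is a law, and the second follows by
integration. A bounded law $\eta$ satisfies $s\eta'(s)\to0$, since otherwise
$|\eta|$ would grow at least like a multiple of $\log s$. Applying this repeatedly
to $\eta=sg'/g-c$, we find that $(s\,\dd/\dd s)^j\eta\to0$ for all $j\ge0$. It
remains to write $g(Ns)/g(N)=s^c\exp\int_1^s\eta(Nu)\,\dd u/u$.
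\end{proof}

\subsection{Saddle Points and Elements}\label{elements}
Let $h$ first be a non-constant polynomial with positive leading coefficient, and
let $\Re(t)>0$. The residue theorem gives~\eqref{lind}, with $\cal C$ the
positively oriented boundary of the half-strip $\Re(s)\ge\frac12$, $|\Im(s)|\le1$;
compare~\cite{Li} and~\cite[\S1]{FGS}. Expanding the kernel as a geometric series
on the two horizontal sides leads to the integrals
\begin{equation}\label{pieces}
\int \e^{-t\,h(s)}\,\ee(ms)\,\dd s,\qquad m\in\Z.
\end{equation}
As $t$ approaches a point $2\im\pi y$ with $y>0$ small, the integrand for $m\ge1$
acquires a real saddle point, at $h'(s)=m/y$. These are the stationary points of
van der Corput's transformation of exponential sums~\cite[Ch.~3]{GK}. Their
phases define the elements that we shall look for in~$f$.

The definition makes sense for any law $h$ that tends to $+\infty$ and has finite
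index $c\ge2$. Such a law is ultimately strictly convex. Its Legendre transform
$h^*(u):=\max_s(us-h(s))$, taken over large~$s$, has as derivative the inverse
function of~$h'$. Thus $h^*$ is a law of index
\[
\rho:=\frac{c}{c-1}\in{]1,2]}.
\]
The \emph{$m$th element} is
\[
z_m(y):=\ee\bigl(\phi_m(y)-\tfrac18\bigr),\qquad
\phi_m(y):=\max_s\bigl(ms-yh(s)\bigr)=y\,h^*(m/y).
\]
We examine the elements on the scale
\begin{equation}\label{scale}
y=\frac{vN}{h(N)},\qquad N\to\infty,
\end{equation}
with $v$ in a compact subset of ${]0,\infty[}$.

For general coefficients $a_k$, the representation~\eqref{lind} is not available.
We therefore use the saddle-point correspondence between harmonics and elements
in the inverse direction. Integrating a monomial $x^n$ against the $m$th element
returns the harmonic in~\eqref{pieces}, conjugated, at the point $s=h^{-1}(n)$.
Since every harmonic equals~$1$ at the poles of the kernel, all the monomials
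$x^{n_k}$ contribute with the same phase.

\begin{lemma}[Resonance]\label{res}
Let $n_k=h(k+\oh(1))$. Fix $m\ge1$ and a smooth function $w\ge0$ with compact
support in\/ ${]0,\infty[}$. With $y$ as in~\eqref{scale}, we have, uniformly in
$k\ge1$,
\[
\int w(v)\,\ee(-yn_k)\,\overline{z_m(y)}\,\dd v=N^{-1/2}\bigl(g_m(k/N)+\oh(1)\bigr),
\]
where
\[
g_m(s):=w(v)\Bigl(\frac{v}{\rho s^c}\Bigr)^{1/2}\quad\hbox{evaluated at}\quad
v=\frac{m}{cs^{c-1}}.
\]
\end{lemma}
\begin{proof}
Put $H_N(s):=h(Ns)/h(N)$ and
\[
\psi_N(v):=\phi_m(y)/N=\max_s\bigl(ms-vH_N(s)\bigr).
\]
By Lemma~\ref{index} and the implicit function theorem, $\psi_N$ converges locally
uniformly, with its derivatives, to $\psi(v)=\max_s(ms-vs^c)$. This last maximum
is attained where $cvs^{c-1}=m$, and
\[
\psi'(v)=-s^c,\qquad \psi''(v)=\rho s^c/v>0.
\]
With $\lambda_k:=n_k/h(N)$, the integrand equals
$w(v)\,\ee\bigl(\frac18-N(v\lambda_k+\psi_N(v))\bigr)$.

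Let $I$ be a large compact interval of ${]0,\infty[}$. If $k/N\notin I$, then
$g_m(k/N)=0$. Moreover, since $\lambda_k$ increases with~$k$, the derivative
$\lambda_k+\psi_N'$ stays away from zero on the support of~$w$. One integration by
parts then gives the bound $\Oh(1/N)$.

If $k/N\in I$, write $\lambda_k=H_N(s_k)$, where $Ns_k=k+\oh(1)$ uniformly. The
phase $v\lambda_k+\psi_N(v)$ is stationary only at $v_k=m/H_N'(s_k)$, and its value
there is $ms_k$. On a compact interval containing the support of~$w$ and all
the~$v_k$, the phases are bounded in $C^4$ and their second derivatives are
bounded below by a positive constant. The stationary phase
formula~\cite[Th.~7.7.5]{Ho} thus applies uniformly, and it gives
\[
\frac{w(v_k)}{\sqrt{N\psi_N''(v_k)}}\;\ee(-mNs_k)+\Oh(1/N).
\]
Finally, $\ee(-mNs_k)=\ee(-mk+\oh(1))=1+\oh(1)$.
\end{proof}

For $h(s)=s^c$, the elements are boundary values of functions
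$\exp(\gamma t^{\theta})$ with $\theta=-1/(c-1)$. Lemma~\ref{res} is then a variant
of the saddle-point analysis of essential singularities in~\cite[\S4]{FGS}. The
oscillation $\cos(2\sqrt{\log z}-\pi/4)$, obtained there from $\e^{-1/s}$,
corresponds to the squares.

\section{\bf Constraints Imposed by a Differential Equation}\label{sec-crit}

The derivatives of a D-algebraic function are rational functions of finitely many
of them, with degrees that grow only linearly. This classical fact has two
consequences.

\begin{lemma}\label{count}
Let $f\in\C[[x]]$ be D-algebraic and not constant. There are constants $C$ and~$r$
such that the following holds for all integers $K,L\ge1$.

$(i)$~The products of at most $L$ linear combinations of
$f,\vartheta f,\dots,\vartheta^Kf$ span a complex vector space of dimension at
most $(CKL)^{r+1}$.

$(ii)$~Suppose that $f$ converges for $|x|<1$. Consider any $L$ expressions
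$\Re(\alpha\,\vartheta^jf(x))-\beta$, with $j\le K$, $\alpha\in\C$, and
$\beta\in\R$. The vector of their signs takes at most $(CKL)^{2r+2}$ values as $x$
ranges over the disc, outside a discrete set that depends only on~$f$.
\end{lemma}
\begin{proof}
The series $\vartheta^jf$ are algebraically dependent over~$\C$. Choose a relation
\begin{equation}\label{ade}
Q(Y)=0,\qquad Y:=(f,\vartheta f,\dots,\vartheta^rf),\qquad
0\ne Q\in\C[y_0,\dots,y_r],
\end{equation}
with $r$ minimal, and then of minimal total degree. By minimality,
$S:=(\partial Q/\partial y_r)(Y)$ is a non-zero series. Applying $\vartheta$
to~\eqref{ade} shows that $S\vartheta^{r+1}f$ is a polynomial in~$Y$. Hence
$S\vartheta$ maps polynomials in~$Y$ to polynomials in~$Y$, and raises degrees by a
bounded amount. From the identity
\[
\vartheta\Bigl(\frac{R}{S^{2j}}\Bigr)
=\frac{S\cdot S\vartheta R-2jR\cdot S\vartheta S}{S^{2j+2}},
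\]
it follows by induction that $S^{2K}\vartheta^jf$ is a polynomial in~$Y$ of degree
$\Oh(K)$ for $0\le j\le K$.

$(i)$~After multiplication by $S^{2KL}$, the products become polynomials of degree
$\Oh(KL)$ in the $r+1$ components of~$Y$.

$(ii)$~Remove the zeros of~$S$. Multiplication by $|S|^{4K}$ preserves signs, and
turns each expression into a real polynomial of degree $\Oh(K)$ in the $2r+2$ real
and imaginary parts of~$Y(x)$. By Warren's theorem~\cite{Wa}, in the form that
allows the sign zero~\cite{PR}, $L$~real polynomials of degree at most~$d$ in $\nu$
variables have $\Oh_\nu((dL)^\nu)$ sign vectors.
\end{proof}

We can now state the criterion. In its proof, the use of sign counts is borrowed
from learning theory~\cite{GJ}, and the exponential moment is bounded by the
classical device of Riesz products.

\begin{proposition}[Oscillation criterion]\label{crit}
Let $f$ be D-algebraic, non-constant, and analytic for $|x|<1$, and let
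$B,\delta>0$. Let $x$ be a random point of the disc whose distribution has no
atoms. For $1\le m\le J$, let $X_m$ be a constant multiple of some
$\vartheta^jf(x)$ with $j\le K$, where $K\ge2$, and let $z_m$ be a random variable
of modulus~$1$. Assume that
\begin{gather}
\EE|X_m|^2\le B,\qquad \Re\,\EE(X_m\overline{z_m})\ge\delta
\qquad(1\le m\le J),\label{c1}\\
\Bigl|\EE\prod_{m}z_m^{\varepsilon_m}\Bigr|\le2^{-J}
\qquad\bigl(0\ne\varepsilon\in\{0,\pm1\}^J\bigr).\label{c2}
\end{gather}
Then $J\le C'\log K$, where $C'$ depends only on $f$, $B$, and~$\delta$.
\end{proposition}
\begin{proof}
We first round the $X_m$. Fix an integer $R\ge2(2+B)/\delta$. Set
\[
q(X):=\bigl(\lfloor R\,\Re X\rfloor+\im\lfloor R\,\Im X\rfloor\bigr)/R
\quad\hbox{if}\quad |\Re X|<R\hbox{ and }|\Im X|<R,
\]
and $q(X):=0$ otherwise. Then $|q(X)|\le2R$ and $|X-q(X)|\le(2+|X|^2)/R$. Put
$b_m:=q(X_m)/(2R)$ and $\kappa:=\delta/(4R)$. By~\eqref{c1},
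\begin{equation}\label{lower}
|b_m|\le1,\qquad \EE\sum_m\Re(b_m\overline{z_m})\ge\kappa J.
\end{equation}
The vector $(b_m)$ is determined by the signs of $\Re X_m-i/R$ and $\Im X_m-i/R$
for the integers $|i|\le R^2$. By Lemma~\ref{count}$(ii)$, it lies almost surely in
a set $\cal B$ of at most $(6CR^2KJ)^{2r+2}$ vectors.

Fix $\beta\in\cal B$. For $|u|\le1$, convexity gives
$\e^{\kappa u}\le\cosh\kappa+u\sinh\kappa$, so that
\[
\EE\exp\Bigl(\kappa\sum_m\Re(\beta_m\overline{z_m})\Bigr)
\le(\cosh\kappa)^J\;\EE\prod_m\bigl(1+\Re(\beta_m\overline{z_m})\tanh\kappa\bigr).
\]
The product is a combination of the monomials $\prod z_m^{\varepsilon_m}$. Its
constant term is~$1$, and the moduli of its coefficients add up to at most~$2^J$.
By~\eqref{c2}, its expectation is at most~$2$. Now use~\eqref{lower} and Jensen's
inequality, then sum over~$\cal B$:
\[
\e^{\kappa^2J}\le\EE\exp\Bigl(\kappa\sum_m\Re(b_m\overline{z_m})\Bigr)
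\le2\,(6CR^2KJ)^{2r+2}\,\e^{\kappa^2J/2}.
\]
This implies $J=\Oh(\log K)$.
\end{proof}

\section{\bf Series with Superpolynomial Gaps}\label{sec-super}

We prove Part~$(iii)$ of Theorem~\ref{main}. Let $f$ be D-algebraic, with all
$a_k\ne0$.

We begin by recalling the argument of Maillet and Ostrowski. Let $D$ be the degree
of~$Q$ in~\eqref{ade}. The operator
$\cal L=\sum_j(\partial Q/\partial y_j)(Y)\vartheta^j$ is non-zero, so that
$\cal L=x^\nu\cal L_0(\vartheta)+\Oh(x^{\nu+1})$ with $\nu\ge0$ and $\cal L_0$ a
non-zero polynomial. Let $T$ be the tail of~$f$ that starts at $x^{n_{k+1}}$.
Replacing $f$ by $f-T$ in $Q(Y)$ gives $-\cal LT+\Oh(x^{2n_{k+1}})$, which has
valuation exactly $\nu+n_{k+1}$ for large~$k$. But the result is a polynomial of
degree at most $Dn_k$. Hence $n_{k+1}\le Dn_k$ for $k\ge k_0$.

Now let $K>k_0$. Starting from $n_{k_0}$, select repeatedly the first exponent that
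is more than twice the one last selected. This produces $L$ of the exponents
$n_1,\dots,n_K$, where
\[
\frac{\log(n_K/n_{k_0})}{\log 2D}\le L\le K,
\]
and their $2^L$ subset sums are distinct. For $k\le K$, the series
$\prod_{j<k}(\vartheta-n_j)f$ is a linear combination of $f,\dots,\vartheta^Kf$ and
has valuation~$n_k$. Multiplying these series over subsets of the selected
exponents, we obtain $2^L$ series with distinct valuations, which are thus
linearly independent. Lemma~\ref{count}$(i)$ gives $2^L\le(CK^2)^{r+1}$. Therefore
$\log n_K=\Oh(\log K)$, as claimed.

\section{\bf Series with Polynomial Gaps}\label{sec-poly}

In the first two subsections, $h$, $n_k$, and $a_k$ satisfy the assumptions of
Theorem~\ref{main}$(i)$, and $h$ has finite index $c\ge2$. After multiplying $f$ by
a constant, we may assume that there is $\alpha>0$ such that
\begin{equation}\label{mean}
\liminf_{N\to\infty}\frac1N\sum_k\Re(a_k)\,g(k/N)\ge\alpha\int_0^\infty g(s)\,\dd s
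\end{equation}
for every continuous $g\ge0$ with compact support. (When $(a_k)$ has a mean value,
approximate $g$ by step functions.)

Fix once and for all a smooth probability density $w_0$ with compact support in
${]0,1[}$. Given an integer $M\ge2$, we let $v$ be a random variable of density
$w(v):=w_0(v-M/c)$, and we define $y$ by~\eqref{scale}. The random point of the
criterion is
\[
x=\exp\Bigl(-\frac{M^2}{h(N)}-2\im\pi y\Bigr).
\]
We use the elements $z_m=z_m(y)$ with $M\le m\le2M$. Limits in~$N$ are always taken
with $M$ fixed.

\subsection{Asymptotic Analysis of the Derivatives}
A derivative of high order selects a narrow band of exponents, and we centre this
band on the $m$th saddle point. Put
\[
d_m:=\lfloor M^2(m/M)^\rho\rfloor,\qquad \mu_m:=\frac{d_m}{M^2},\qquad
W_m(\lambda):=\Bigl(\frac{\lambda}{\mu_m}\,\e^{1-\lambda/\mu_m}\Bigr)^{d_m}.
\]
Then $M^2\le d_m\le4M^2$, and $W_m(\lambda)$ is a constant multiple of
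$\lambda^{d_m}\e^{-M^2\lambda}$. With $\lambda_k=n_k/h(N)$, the variable
\[
X_m:=\Bigl(\frac MN\Bigr)^{1/2}\sum_{k\ge1}a_kW_m(\lambda_k)\,\ee(-yn_k)
\]
is therefore a constant multiple of $\vartheta^{d_m}f(x)$.

\begin{lemma}\label{moments}
There are constants $B,\delta>0$, independent of~$M$, such that the
inequalities~\eqref{c1} hold for $M\le m\le2M$ and all sufficiently large~$N$.
\end{lemma}
\begin{proof}
When $k/N$ stays in a compact subset of ${]0,\infty[}$, we have
$\lambda_k=(k/N)^c+\oh(1)$. For $k\ge N$, the ratio of $\lambda_k$ to $k/N$ is
bounded below by a positive constant. Also, for fixed~$M$, both $W_m(\lambda)$ and
$W_m(\lambda)^2/\lambda$ are $\Oh(\e^{-\lambda})$. By dominated convergence, the
Riemann sums below therefore tend to the corresponding integrals, and
$\sum_kW_m(\lambda_k)=\Oh(N)$. In the rest of the proof, $C_1,C_2,C_3$ do not
depend on $M$, $m$, or~$N$.

$(i)$~\emph{Mean square.} The inequality of Montgomery and Vaughan~\cite{MV} states
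that the integral of $|\sum b_k\ee(\xi_kv)|^2$ over an interval of length~$1$ is
at most $\sum|b_k|^2(1+\frac32\Delta_k^{-1})$, where $\Delta_k$ is the distance from
$\xi_k$ to the nearest other frequency. Here $\xi_k=-N\lambda_k$. Since
$n_{k+1}-n_k\sim h'(k)\sim cn_k/k$, we have $\Delta_k^{-1}\le C_1k/(N\lambda_k)$.
Hence
\[
\limsup_{N\to\infty}\EE|X_m|^2
\le C_2M\int_0^\infty W_m(s^c)^2\,(1+s^{1-c})\,\dd s .
\]
Substitute $s^c=\mu_mu$ and recall that $1\le\mu_m\le4$. By Stirling's formula, the
integral is at most $C_3d_m^{-1/2}\le C_3/M$. This provides~$B$.

$(ii)$~\emph{Correlation.} Lemma~\ref{res} gives
\[
\EE(X_m\overline{z_m})=\frac{M^{1/2}}{N}\sum_ka_kW_m(\lambda_k)g_m(k/N)+\oh(1).
\]
We apply~\eqref{mean} and change to the variable $v=m/(cs^{c-1})$. The lower limit
of the real part is then at least
\begin{equation}\label{corr}
\alpha M^{1/2}\int W_m(s^c)\,\Bigl(\frac{v}{\rho s^c}\Bigr)^{1/2}
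\frac{s}{(c-1)v}\;w(v)\,\dd v.
\end{equation}
On the support of~$w$, we have $M/c\le v\le M/c+1$, so that
$s^c=(m/(cv))^\rho=\mu_mu$ with $u=1+\Oh(1/M)$. Consequently
\[
\log W_m(s^c)=d_m(\log u+1-u)=\Oh(1),
\]
uniformly in $M$ and~$m$. As $s$ and $v/M$ lie between positive constants, the
quantity~\eqref{corr} is bounded below by a positive constant~$2\delta$.
\end{proof}

\subsection{Independence of the Elements}
Lemma~\ref{moments} holds for the squares as well. The assumption
$h(s)/s^2\to\infty$ enters only in the next step.

\begin{lemma}\label{indep}
There are sets of integers $\cal M=\cal M(M)\subset[M,2M]$, with
$|\cal M|/\log M\to\infty$, such that for every non-zero
$\varepsilon\in\{0,\pm1\}^{\cal M}$,
\[
\lim_{N\to\infty}\EE\prod_{m\in\cal M}z_m^{\varepsilon_m}=0.
\]
\end{lemma}
For the cubes, one can simply take the primes of $[M,2M]$, since the numbers
$p^{3/2}$ are linearly independent over the rationals. For a general index we
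build many sums out of differences of increasing order, in the spirit
of~\cite{HRR}.
\begin{proof}
Up to a constant of modulus~$1$, the product is $\ee(\Phi(u_N/v))$, where
$u_N:=h(N)/N$ tends to infinity and
\[
\Phi(u):=\frac1u\sum_{m\in\cal M}\varepsilon_m\,h^*(mu).
\]
It suffices to choose $\cal M$ so that each of these laws has index $\rho-1>0$.
Indeed, $|\Phi(u_N)|$ then tends to infinity, and
$\Phi(u_N/v)/\Phi(u_N)\to v^{1-\rho}$ in $C^2$ by Lemma~\ref{index}. One integration
by parts gives the conclusion.

$(i)$~\emph{The case $c>2$.} Here $1<\rho<2$. Let $\cal M$ be a maximal subset of the
integers of $[M,2M]$ such that $\sum\varepsilon_mm^\rho\ne0$ for all non-zero
$\varepsilon\in\{0,\pm1\}^{\cal M}$. Since $h^*(mu)\sim m^\rho h^*(u)$, each $\Phi$
has the required index. By maximality, every number $m^\rho$ with $M\le m\le2M$ is a
combination, with coefficients $0,\pm1$, of those with $m\in\cal M$. Hence the
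signed sums of at most $E$ such numbers, repetitions allowed, take at most
$(2E+1)^{|\cal M|}$ values.

We now exhibit many values. Hua's bound in Tarry's problem~\cite{Hua} provides, for
each $j\ge2$, two families $(p_i)$ and $(p'_i)$ of $\Oh(j^2\log j)$ non-negative
integers whose power sums agree in degrees $0,\dots,j-1$ and differ in degree~$j$.
Put
\[
D_j(m):=\sum_i\bigl((m+p_i)^\rho-(m+p_i')^\rho\bigr).
\]
Since $\rho$ is not an integer, the binomial series gives
$D_j(m)\sim\gamma_jm^{\rho-j}$ and $D_j'(m)\sim\gamma_j(\rho-j)m^{\rho-j-1}$, with
$\gamma_j\ne0$. For large~$M$, the values of $D_j$ at the integers of $[M,3M/2]$ are
thus $\Oh(M^{\rho-j})$, and any two differ by at least a constant times
$M^{\rho-j-1}$. Fix $\nu\ge1$. For large~$M$, the sums
\[
D_2(m_1)+D_4(m_2)+\dots+D_{2\nu}(m_\nu),\qquad M\le m_1,\dots,m_\nu\le 3M/2,
\]
are then pairwise distinct. Each is a signed sum of $\Oh(\nu^4)$ numbers $m^\rho$
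with $M\le m\le2M$. It follows that $(M/2)^\nu\le(C_4\nu^4)^{|\cal M|}$, with $C_4$
absolute. Therefore $\liminf|\cal M|/\log M\ge\nu/\log(C_4\nu^4)$, and $\nu$ is
arbitrary.

$(ii)$~\emph{The case $c=2$.} Write $h^*(u)=u^2\ell(u)$, where $\ell$ is a positive
law of index~$0$. For any $A>0$ we have $h(s)\ge As^2$ for large~$s$, hence
$h^*(u)\le u^2/(4A)$ for large~$u$. Thus $\ell\to0$. The law $\ell_1(u):=u\ell'(u)$ is
then non-zero, and $\ell_1=\oh(\ell)$. Its index cannot be negative, for
$\ell(u)=-\int_u^\infty\ell_1(s)\,\dd s/s$ would then have negative index too. So
$\ell_1$ has index~$0$, and $\ell(mu)-\ell(u)=\ell_1(u)(\log m+\oh(1))$. This gives
\[
\Phi(u)=u\,\ell(u)\sum\varepsilon_mm^2
+u\,\ell_1(u)\Bigl(\sum\varepsilon_mm^2\log m+\oh(1)\Bigr).
\]
Let $\cal M$ consist of the primes of $[M,2M]$, whose number is of order $M/\log M$.
By unique factorization, $\sum\varepsilon_mm^2\log m\ne0$. Hence $\Phi$ is
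asymptotic to a non-zero multiple of $u\ell(u)$ or of $u\ell_1(u)$, and it has
index~$1$.
\end{proof}

\subsection{Completion of the Proof of Theorem~\ref{main}$(i)$}
Suppose that $f$ is D-algebraic. Infinitely many $a_k$ are non-zero, and the $k$th
exponent that actually occurs in~$f$ is at least~$n_k$. By Part~$(iii)$, the index
of~$h$ is therefore finite.

Fix $M$ and take $N$ large. By Lemmas~\ref{moments} and~\ref{indep}, the variables
$X_m$ and $z_m$, for $m\in\cal M$, satisfy \eqref{c1} and~\eqref{c2}, and they
involve derivatives of order at most $4M^2$. Proposition~\ref{crit} gives
$|\cal M|\le C'\log(4M^2)$, with $C'$ independent of~$M$. For large~$M$, this
contradicts Lemma~\ref{indep}.

\section{\bf Series with Quadratic Gaps}\label{sec-quad}

It remains to prove Part~$(ii)$. The series is rational if $\deg P=1$, and
Part~$(i)$ applies if $\deg P\ge3$. Let then $P(k)=A(k+a)^2+A'$. By changing
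finitely many terms we may assume $0\le a<1$. The substitution $x=\e^{-t/A}$ reduces
the question to the function
\[
F(t):=\sum_{k\ge0}\e^{-t(k+a)^2},\qquad t>0.
\]
The symmetry condition of the theorem means that $a=0$ or $a=\frac12$. In these
cases $F$ is, up to an additive constant, half of a theta series, so it is
D-algebraic~\cite{Ja}. From now on we assume that $2a\notin\Z$.

\subsection{Polar Singularities}
Put $z:=\pi^2/t$ and $b:=2a-1$, so that $|b|<1$. For $z>0$, define
\[
S_\pm(z):=\int_0^{\infty\e^{\pm\im\pi/8}}\e^{-zs^2}\,\frac{\sin\pi bs}{\sin\pi s}\,\dd s,
\qquad
\Psi(z):=2\im\sum_{m\ge1}\sin(2\pi am)\,\e^{-m^2z}.
\]

\begin{lemma}\label{polar}
We have $S_-=S_++\Psi$ and
\begin{equation}\label{decomp}
\sqrt{t/\pi}\;F(t)=\frac12-S_+(z)+\sum_{m\ge1}\ee(-am)\,\e^{-m^2z}.
\end{equation}
\end{lemma}
\begin{proof}
The first identity is the residue theorem between the two rays. For the second,
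start from
\[
\sqrt{t/\pi}\;\e^{-tu^2}=\int_{\im-\infty}^{\im+\infty}\e^{-zs^2}\,\ee(us)\,\dd s,
\]
and sum over $u=k+a$. The result is a Lindel\"of integral,
\[
\sqrt{t/\pi}\;F(t)=-\frac1{2\im\pi}\int_{\im-\infty}^{\im+\infty}
\e^{-zs^2}(\cos\pi bs+\im\sin\pi bs)\,\frac{\pi}{\sin\pi s}\,\dd s.
\]
The cosine gives an odd integrand, which contributes half the sum of its residues,
namely $\frac12\sum_{m\in\Z}\cos(2\pi am)\e^{-m^2z}$. The sine gives an even
integrand, regular at~$0$. Moving the contour to the rays of arguments $7\pi/8$ and
$\pi/8$ shows that it contributes $-\frac12(S_++S_-)=-S_+-\frac12\Psi$.
\end{proof}

\subsection{Hypertranscendence Resulting from Polar Singularities}
The argument that follows is an elementary form of \'Ecalle's principle that alien
derivatives solve the linearized equation~\cite{Ec}.

\begin{proposition}
If $2a\notin\Z$, then $S_+$ and $F$ are hypertranscendental.
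\end{proposition}
\begin{proof}
For $Q\in\C[y_0,y_1,\dots]$, write $Q[g]:=Q(g,g',\dots)$, with derivatives taken
in~$z$. Let $\cal I$ be the ideal of those $Q$ for which $Q[S_+]=0$.

$(i)$~The functions $S_\pm$ are Laplace transforms, along the rays
$\arg\zeta=\pm\pi/4$, of $\sin(\pi b\sqrt\zeta)/(2\sqrt\zeta\sin\pi\sqrt\zeta)$.
Differentiation corresponds to multiplication by $-\zeta$, and products correspond
to convolutions. Hence $Q[S_\pm]-Q(0)$ are the Laplace transforms along these rays
of one and the same germ. This germ is $\zeta^{-1/2}$ times a convergent series
in~$\zeta^{1/2}$, and it continues analytically along both rays with polynomial
growth. If the germ and $Q(0)$ both vanish, then $Q[S_+]=Q[S_-]=0$. Otherwise, by
Watson's lemma, $Q[S_+]$ is asymptotic to a non-zero multiple of a power of~$z$ as
$z\to+\infty$.

We draw two conclusions. First, $Q\in\cal I$ implies $Q[S_-]=0$. Second, suppose
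that polynomials $Q_j$ involve a fixed finite set of monomials, with coefficients
of polynomial growth in~$j$. Then
\begin{equation}\label{separate}
\sum_{j\ge0}\e^{-jz}Q_j[S_+]=0\quad\Longrightarrow\quad
Q_j\in\cal I\hbox{ for all }j,
\end{equation}
since the first non-zero term would dominate the sum of the others.

$(ii)$~Let $Q\in\cal I$, and expand $Q[g+\Psi]=\sum_j\e^{-jz}Q_j[g]$. This vanishes at
$g=S_+$ by Lemma~\ref{polar}, so that all the $Q_j$ lie in~$\cal I$. By induction
on~$l$, every member of $\cal I$ therefore vanishes at $S_++l\Psi$ for all integers
$l\ge0$. Now $Q[S_++l\Psi]$ is a polynomial in~$l$, so its linear coefficient is
zero:
\[
\sum_{m\ge1}\sin(2\pi am)\,\e^{-m^2z}\sum_i(-m^2)^i\,
\frac{\partial Q}{\partial y_i}[S_+]=0.
\]
Since $2a\notin\Z$, infinitely many of the sines are non-zero.
By~\eqref{separate}, the inner sum vanishes for infinitely many~$m$, whence
$\partial Q/\partial y_i\in\cal I$ for every~$i$. Thus $\cal I$ is closed under
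partial differentiation. As $1\notin\cal I$, we conclude that $\cal I=\{0\}$.

$(iii)$~If $F$ were D-algebraic, then by~\eqref{decomp} some non-zero $Q$ would
vanish at $S_+-\sum_{m\ge1}\ee(-am)\e^{-m^2z}$. Expanding in powers of $\e^{-z}$
gives a relation as in~\eqref{separate}, with $Q_0=Q$. Hence $Q\in\cal I$, a
contradiction.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{\bf Conclusion}

The elements of a Lindel\"of integral can refute non-linear differential equations
as well as linear ones, once they are counted. Among series with unit coefficients
and exponents given by a law, this shows that no D-algebraic series has gaps of a
larger order than those of the theta function. The count is robust enough to allow
irregular coefficients and perturbed exponents.

We have not proved that $n_k/k^2\to\infty$ implies hypertranscendence for
\emph{arbitrary} exponents and coefficients. Part~$(iii)$ reduces that question to
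exponents of polynomial growth. In that range, our argument needs the exponents to
follow a law and the coefficients to resonate with it. A simple case that escapes
the method is $\sum\mu(k)x^{k^3}$, where $\mu$ is the M\"obius function.

\end{document}
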